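\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\setlist[enumerate]{label=(\roman*)}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
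\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}

\title{The tame inverse Galois problem for classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $q$ be an odd prime power. We prove that the special linear, special unitary, symplectic and orthogonal groups $\SL_n$, $\SU_n$, $\Sp_n$, $\Omega_n$, $\Omega_n^{\pm}$ over $\F_q$ are Galois groups of tamely ramified extensions of $\Q$ in every sufficiently large dimension. This answers Birch's question for all but finitely many simple groups of Lie type over $\F_q$. The proof combines Mumford curves with trivalent reduction, middle convolution and quadratic twists.
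\end{abstract}

\maketitle

\section{Introduction}

An extension of number fields is \emph{tame} when no finite place is wildly ramified in it. Birch \cite[p.~35]{Bir} asked whether every finite group is the Galois group of a tame extension of $\Q$. This is known for soluble groups and for $S_n$, $A_n$, $M_{11}$ and $M_{12}$; see \cite{PV} and the introduction of \cite{AV11}. It is also known for $\GSp_{2g}(\F_p)$ with $p$ odd. That family was treated by Arias-de-Reyna--Vila in low genus \cite{AV09,AV11}, by Bisatt--Dokchitser under a Goldbach-type hypothesis \cite{BD}, and by Bisatt in general \cite{Bis}.

Our main result covers all four families of classical groups, over every finite field of odd order.

\begin{theorem}[=\ref{main}]\label{intro1}
Let $q$ be a power of an odd prime $p$. There is an $n_0(q)$ such that, for $n\geqslant n_0(q)$, each of the groups
$$
 \SL_n(q),\qquad \SU_n(q),\qquad \Sp_n(q),\ \Omega_n^{+}(q),\ \Omega_n^{-}(q)\ \ (n\text{ even}),\qquad \Omega_n(q)\ \ (n\text{ odd})
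$$
is the Galois group of infinitely many tame extensions $F/\Q$. At any prescribed finite set of places $v$, the completions of $F$ can be required to lie in $\Q_v(\zeta_p)$. The same holds over every number field.
\end{theorem}

Tameness passes to subfields, and there are only finitely many exceptional Lie types. This gives the following.

\begin{corollary}
For every odd prime power $q$, all but finitely many finite simple groups of Lie type over $\F_q$ are Galois groups of tame extensions of $\Q$.
\end{corollary}

For symplectic groups over prime fields, the bound is uniform.

\begin{theorem}[=\ref{uniform}]
There is an absolute constant $g_0$ such that $\Sp_{2g}(\F_p)$ and $\PSp_{2g}(\F_p)$ are Galois groups of tame extensions of $\Q$ for all $g\geqslant g_0$ and all odd primes $p$.
\end{theorem}

Without the condition on ramification, various classical groups of large rank were realised over $\Q$ by V\"olklein \cite{Vol}, Thompson--V\"olklein \cite{TV} and Dettweiler--Reiter \cite{DR}. Zywina \cite{Zyw} realised many simple orthogonal groups over prime fields. Nesterov \cite{Nes} recently treated simple linear and unitary groups of even dimension under congruence conditions. These works do not address tameness.

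We borrow from \cite{BD} the idea of obtaining tame $p$-torsion from a Mumford curve whose periods are $p$-th powers. The torsion of a Jacobian cannot give the groups of Theorem~\ref{intro1} directly, since it has even dimension and Galois preserves its pairing only up to the cyclotomic character. We use instead the second cohomology of a surface. The next example is the model.

\begin{example}
Let $E\colon y^2=f(t)$ and $E'$ be Tate curves over $\Q_p$ whose parameters are $p$-th powers. The module $Q=H^1(E',\F_p)\otimes H^1(E,\F_p)(1)$ has an invariant pairing with values in $\F_p$, and it is trivial over the tame field $\Q_p(\zeta_p)$. It is the cohomology of the $t$-line with coefficients in the constant sheaf $H^1(E',\F_p)(1)$, twisted by $\sqrt{f(t)}$.
\end{example}

We replace the constant sheaf by an irreducible local system $\cL$ and let $f$ vary among polynomials of degree $2g$. The monodromy is then a whole classical group, while a suitable degenerate fibre is an orthogonal sum $U\perp Q^{g}$ with $U$ trivial and $Q$ as in the example. The sheaf $\cL$ is built from a curve with an action of a $2$- or $3$-dimensional classical group over $\F_q$, which determines the field and the type. The key point is that curves with an action of \emph{any} finite group occur in rational families over $\Q$ that contain Mumford curves with $p$-th power periods.

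\medskip
\noindent\textbf{Layout.}
In \S2 we reduce the problem to finding one degenerate fibre. The Mumford curves are constructed in \S3. In \S4 we determine the monodromy and the degeneration of a family of quadratic twists. In \S5 we construct $\cL$, and in \S6 we show that every large dimension occurs.

\begin{remark}
The bound $n_0(q)$ is very large, and nothing is proved here about groups of small rank. We also do not treat characteristic $2$: the proof uses quadratic characters, and the fact that $-1$ is a $p$-th power.
\end{remark}

\begin{notation}
Fix an odd prime $p$, a power $q$ of $p$, and one of the following types.
\begin{center}
\begin{tabular}{c|l|l|l|l|c}
type & $\F$ & form on $V$ & $I(V)$ & $G(V)$ & $e$\\ \hline
L & $\F_q\times\F_q$ & hermitian & $\GL_n(q)$ & $\SL_n(q)$ & $q-1$\\
U & $\F_{q^2}$ & hermitian & $\GU_n(q)$ & $\SU_n(q)$ & $q+1$\\
S & $\F_q$ & alternating & $\Sp_n(q)$ & $\Sp_n(q)$ & $2$\\
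O & $\F_q$ & symmetric & $\mathrm{O}(V)$ & $\Omega(V)$ & $2$
\end{tabular}
\end{center}
A \emph{space} $V$ is a free $\F$-module of rank $n=\rk V$ with a perfect form as above. In type L the involution of $\F$ exchanges the factors. The group of isometries is $I(V)$. We write $\delta$ for the determinant, or in type O for the pair (determinant, spinor norm). Then $G(V)=\ker\delta$, we have $\delta^e=1$, and $\delta$ is multiplicative in orthogonal sums. Rescaling the form does not change $G(V)$. We also write

\smallskip
\begin{tabular}{@{\quad}ll}
$G_k$ & the absolute Galois group of a field $k$, always of characteristic $0$;\\
$K$, $\cO$ & the field $\Q((\eps))$ and the ring $\Q[[\eps]]$;\\
$\chi(f)$ & the rank one $\F_p$-local system defined by $\sqrt f$.
\end{tabular}
\smallskip

A representation of $G_k$ is \emph{cyclotomic} if it is trivial on $G_{k(\zeta_p)}$. A \emph{rational field} is a finitely generated purely transcendental extension of $\Q$.
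\end{notation}

\section{Reduction to a cyclotomic fibre}

\begin{definition}
A \emph{cyclotomic realisation} of a finite group $G$ consists of
\begin{enumerate}
\item a rational field $k$ inside a field $\Lambda=K((\eps_1))\cdots((\eps_s))$;
\item a dense open subset $B$ of an affine space over $k$, and a homomorphism $\rho\colon\pi_1(B)\to G$ that is surjective on the geometric fundamental group;
\item a point $b\in B(\Lambda)$ such that $b^*\rho\colon G_\Lambda\to G$ is cyclotomic.
\end{enumerate}
\end{definition}

\begin{lemma}\label{reduction}
Suppose $G\neq1$ has a cyclotomic realisation. Let $L$ be a number field and $\Sigma$ a finite set of places of $L$. Then there are infinitely many tame extensions $F/L$ with group $G$ such that $F_w\subset L_v(\zeta_p)$ whenever $w\mid v$ and $v\in\Sigma$.
\end{lemma}

\begin{proof}
Spreading out over the generators of $k$, we may assume $k=\Q$. Enlarge $\Sigma$ so that it contains the places dividing $|G|$. The homomorphism $b^*\rho$ is inflated from some $\theta\colon\Gal(\Q(\zeta_p)/\Q)\to G$. Let $B^\theta\to B$ be the twist by $\theta$ of the $G$-torsor defined by $\rho$. It is finite \'etale, and a point $b'$ of $B$ over a field lifts to $B^\theta$ exactly when $b'^*\rho$ is conjugate to the restriction of $\theta$.

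In particular $B^\theta(\Lambda)\neq\emptyset$. By repeated use of the valuative criterion, a smooth compactification of $B^\theta$ has a $\Q$-point. The implicit function theorem shows that $B^\theta(L_v)$ is non-empty and has open image in $B(L_v)$, for every $v$.

Hilbert's irreducibility theorem is compatible with weak approximation \cite{Eke}. So there are points of $B(L)$ that lie in these open sets for all $v\in\Sigma$ and give infinitely many linearly disjoint extensions with group $G$. They are tame at $v\in\Sigma$ because $L_v(\zeta_p)/L_v$ is tame. They are tame elsewhere because the residue characteristic is prime to $|G|$.
\end{proof}

\section{Mumford curves with trivalent reduction}

As $p$ is odd, the group $\pm(1+\eps\cO)$ consists of $p$-th powers. In particular $K^{\times p}$ is open and closed in $K^\times$.

Let $X/K$ be a smooth projective geometrically connected curve, and $M\subset X(K)$ a finite set. Suppose that $(X,M)$ has a stable pointed model over $\cO$ whose special fibre is a union of copies of $\pp^1_\Q$, each with exactly three special points (nodes or marked points), all rational. A \emph{standard coordinate} at a special point $P$ of a component is a coordinate that is $0$ at $P$ and $1,\infty$ at the other two. There are two of them, $z$ and $z/(z-1)$, and they agree to first order up to sign.

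At a node the model has a formal equation $xy=u$, where $u\in\cO$ and $x,y$ agree to first order with standard coordinates on the two branches. We call $u$ the \emph{parameter} of the node. It is well defined modulo $\pm(1+\eps\cO)$.

\begin{definition}
Such a pair $(X,M)$ is \emph{$p$-trivalent} if $|M|\geqslant2$ and the parameter of every node is a $p$-th power in $K$.
\end{definition}

These normalised parameters and their Schottky uniformisations were studied by Ihara--Nakamura \cite{IN} and Ichikawa \cite{Ich}. For us they replace the period estimates of \cite{BD}.

\begin{proposition}\label{periods}
If $(X,M)$ is $p$-trivalent, then $H^1(X_{\overline K},\F_p)$ is cyclotomic.
\end{proposition}

\begin{proof}
By Mumford's theorem \cite{Mum}, $X=\Omega/\Pi$ for a Schottky group $\Pi\subset\PGL_2(K)$. The universal cover of the formal stable model is a model of $\Omega$, and its special fibre is a tree of lines. Let $\tilde M\subset\Omega(K)$ be the preimage of $M$.

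We claim that the cross-ratio of four distinct points $a,b,c,d\in\tilde M$ is a $p$-th power. Choose a coordinate $z$ on $\pp^1_K$ with $z(a)=\infty$ and $z(b)=0$. Let $v_0,\dots,v_s$ be the components on the path from $a$ to $b$. For each $i$ there is a $\lambda_i\in K^\times$ such that $z/\lambda_i$ reduces to a coordinate on $v_i$ with value $1$ at the third special point. Then $z/\lambda_i$ and $\lambda_{i+1}/z$ reduce to standard coordinates at the node between $v_i$ and $v_{i+1}$. Its parameter is therefore $\lambda_{i+1}/\lambda_i$. The points $c$ and $d$ branch off the path at the third special points of some $v_i$ and $v_j$. Hence
$$
 z(c)/z(d)\in(\lambda_i/\lambda_j)(1+\eps\cO)\subset K^{\times p},
$$
which proves the claim.

Let $\gamma_1,\dots,\gamma_g$ be a basis of $\Pi$, and choose $a,z\in\tilde M$ in different orbits. By \cite[VI.2]{GP}, the Jacobian is the quotient of $\Gm^g$ by the lattice with period matrix
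$$
 Q_{ij}=\prod_{\gamma\in\Pi}\frac{(z-\gamma a)(\gamma_jz-\gamma\gamma_ia)}{(z-\gamma\gamma_ia)(\gamma_jz-\gamma a)}.
$$
Every factor is a $p$-th power by the claim, and so is $Q_{ij}$. The $p$-torsion of the Jacobian is thus generated by $\mu_p^g$ and by $K$-rational points.
\end{proof}

For $P\in M$, let $z_P$ be a local equation of the section $P$ in the stable model that reduces, to first order, to a standard coordinate.

\begin{lemma}\label{double}
Let $(X,M)$ be $p$-trivalent. Let $\pi\in K(X)$ be a function whose poles form a non-empty proper subset $D\subset M$. Suppose that at each $P\in D$ its leading term is $c_Pz_P^{-m_P}$, with
$$
 m_P\in\{1,2\},\qquad c_P\in4K^{\times p}.
$$
Then for all sufficiently small $\eta\in K^\times$, the double cover $Y\colon y^2=1-\eta^p\pi$ of $X$, marked at the points above $M\setminus D$, is $p$-trivalent.
\end{lemma}

\begin{proof}
On a small disc around $P\in D$, choose a coordinate $z=z_P+O(z_P^2)$ with $\pi=c_Pz^{-m_P}$. For small $\eta$ we have $|\eta^p\pi|<1$ outside these discs and on their boundaries. Over that region $Y$ consists of two sheets, on which $y$ is close to $1$ and to $-1$.

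Over the disc at $P$, put
$$
 u=c_P\eta^p/4,\qquad x_\pm=z\Bigl(\frac{1\pm y}{2}\Bigr)^{2/m_P}.
$$
Then $x_+x_-=u^{2/m_P}$, and the preimage of the disc is an annulus with coordinate $x_+$. At the end where $y$ is close to $\pm1$ we have $|x_\pm/z_P-1|<1$. A unit on an annulus is a monomial times a function within distance less than $1$ of the constant $1$. So the preimage of the whole residue disc of $P$ is the annulus of a node with parameter $u^{2/m_P}\in K^{\times p}$.

The stable reduction of $Y$ therefore consists of two copies of that of $X$, glued at the points of $D$. The annuli of the old nodes are unchanged, and so are their parameters.
\end{proof}

We now construct $p$-trivalent curves with many automorphisms, in rational families. The covers used are of Harbater--Mumford type in the sense of Fried \cite{Fri}.

\begin{proposition}\label{curves}
Let $N\geqslant4$, and let $\tau\in S_N$ be a product of $l$ disjoint transpositions, where $1\leqslant l\leqslant N/3$. For every $m\geqslant0$ there are a rational field $k_1\subset K$, a geometrically connected $S_N$-cover $x\colon X\to\pp^1$ over $k_1$, and distinct points $\alpha,\beta,a_1,\dots,a_m\in\pp^1(k_1)$ with the following properties.
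\begin{enumerate}
\item The cover is unramified over $\alpha,a_1,\dots,a_m$, and its inertia groups over $\beta$ are conjugate to $\langle\tau\rangle$. All points above $\alpha$ and $\beta$ are $k_1$-rational.
\item All stabilisers have order at most $2$, and every transposition has a fixed point.
\item The genus of $X$, and the number of fixed points of each non-trivial element of $S_N$, do not depend on $m$ or $p$.
\item $(X_K,M)$ is $p$-trivalent for an $S_N$-stable set $M$ that contains all points above $\alpha,\beta,a_1,\dots,a_m$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the special fibre.}
Put $S=S_{N+1}$ and $\tau_0=\tau$. Choose transpositions $\tau_1,\dots,\tau_{N-l}$ which, with the $l$ cycles of $\tau$, form the edges of a tree on $\{1,\dots,N+1\}$. The $\tau_i$ may be chosen to generate $S$. Indeed, let the transpositions join $N+1$ to every other letter fixed by $\tau$, and to one letter of each cycle; conjugating by $\tau$ gives the remaining transpositions that move $N+1$.

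Take a trivalent tree $\mathsf T$ with legs labelled $0,\dots,N-l$, and $m$ further legs. Take a copy $\mathsf T_\sigma$ for each $\sigma\in S$, and join leg $i$ of $\mathsf T_\sigma$ to leg $i$ of $\mathsf T_{\sigma\tau_i}$. In the middle of each edge with label $0$, insert a vertex carrying a new leg. This gives a connected trivalent graph without loops, with a left action of $S$.

Let $(X_0,M_0)$ be the pointed stable curve over $\Q$ with this dual graph and rational components. A line with three special points is rigid, so $S$ acts on $X_0$. The stabiliser of a node is trivial, or has order $2$ and exchanges the branches.

\emph{Step 2: smoothing.}
The universal deformation space of $(X_0,M_0)$ is smooth, and the node parameters are coordinates on it (see \cite{IN}). On its tangent space, $S$ permutes these coordinates up to sign. An involution that exchanges the branches of a node fixes the parameter $xy$ of that node. So there is an $S$-invariant tangent vector with all coordinates $\pm1$.

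In characteristic $0$ the action can be linearised, so this vector is tangent to a formal line fixed pointwise by $S$. Restrict the universal curve to this line, substitute $\eps^p$ for its coordinate, and algebraise. We obtain $(X,M)$ over $K$ with an action of $S$, and all node parameters lie in $\pm\eps^p(1+\eps\cO)$. It is $p$-trivalent.

The quotient $X_0/S$ is a tree of lines, so $X/S$ has genus $0$. A point of $X$ with non-trivial stabiliser specialises to such a point of $X_0$, and these are of two kinds. Each inserted component has two rational smooth points fixed by a conjugate of $\tau$, one of which is marked. They lift uniquely to fixed $K$-points. Each node with label $i\geqslant1$ gives two geometric points $x=y=\pm\sqrt u$ fixed by a transposition.

Hence $X\to X/S\cong\pp^1$ has two branch points $0,\infty$ with inertia $\langle\tau\rangle$ and $K$-rational fibres, and $2(N-l)$ branch points with inertia generated by a transposition. We take $\infty$ to lie below the marked points. By Riemann--Hurwitz, $X/S_N$ has genus $0$ as well. It has rational points, and we choose a general coordinate $x$ on it.

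\emph{Step 3: rationality.}
The curve $X$ is the Galois closure of a rational function
$$
 R(x)=\frac{A_1(x)^2A_2(x)}{B_1(x)^2B_2(x)},\qquad B_1=\prod_{i=1}^{l}(x-\alpha_i),\qquad B_2=\prod_{j=1}^{N+1-2l}(x-\beta_j).
$$
Here $\alpha_i,\beta_j\in K$, the polynomial $A_1$ is monic of degree $l$, and $\deg A_2=\deg B_2\geqslant l$. Put $\kappa_i=A_2(\alpha_i)/B_2(\alpha_i)$. The completion of $K(X)$ above $\infty$ is generated over $K((1/R))$ by the elements $\sqrt{\kappa_i/R}$. Its residue field is $K$. So after rescaling $R$ we have $\kappa_i=\gamma_i^2$ with $\gamma_i\in K$.

Functions of this shape are freely parametrised by the $\alpha_i,\beta_j,\gamma_i$, the non-leading coefficients of $A_1$, and the coefficients of the quotient of $A_2$ by $B_1$. Add $m$ more parameters $a_j\in K$: the $x$-coordinates of one point in each of the $m$ free orbits in $M$.

Now perturb all the parameters slightly in $K$. The branching type and the geometric Galois group do not change, and the marked fibres remain rational by Krasner's lemma. The resulting $\cO$-point of the moduli stack of pointed stable curves is congruent to the old one modulo a high power of $\eps$. So the curve remains $p$-trivalent. Open subsets of $K$ are uncountable, and we may therefore take the parameters algebraically independent.

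Let $k_1$ be the field they generate, and put $\alpha=\alpha_1$, $\beta=\beta_1$. The points above $R=\infty$ are $k_1$-rational because the $\kappa_i$ are squares in $k_1$. As $R$ has a double pole at $\alpha$ and a simple pole at $\beta$, we get (i). Parts (ii) and (iii) follow from the branching data in Step 2, and (iv) holds by construction.
\end{proof}

\section{Middle convolution and quadratic twists}

A \emph{local system} on a smooth projective curve $C/k$ will mean a lisse sheaf of finite $\F_p$-vector spaces on a dense open subset $j\colon C^0\to C$, up to shrinking $C^0$. We put
$$
 H(\cF)=H^1(C_{\overline k},j_*\cF)=\im\bigl(H^1_c(C^0_{\overline k},\cF)\to H^1(C^0_{\overline k},\cF)\bigr).
$$
If $\cF$ has no geometric invariants or coinvariants, the Euler characteristic formula reads
\begin{equation}\label{euler}
 \rk H(\cF)=(2g_C-2)\rk\cF+\sum_{P\in C(\overline k)}\bigl(\rk\cF-\rk\cF^{I_P}\bigr),
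\end{equation}
where $I_P$ is the inertia group at $P$.

A local system of spaces, with form valued in $\F$, is said to have \emph{weight $0$}. It has \emph{weight $1$} if instead it carries a perfect form of the opposite symmetry, valued in $\F(-1)$. By Poincar\'e duality, $H(\cF)$ has weight $1$ when $\cF$ has weight $0$, and $H(\cF)(1)$ has weight $0$ when $\cF$ has weight $1$.

A representation on a non-zero free $\F$-module $T$ is \emph{full} if its image spans $\End_\F T$ over $\F_p$. Equivalently, it is semisimple over $\F_p$ with commutant $\F$. A local system is full if its geometric monodromy representation is.

For a local system $\cL$ on the $t$-line, let $\cL_\infty$ be the unique local system on $\Gm$ that agrees with $\cL$ over $k((1/t))$.

\begin{lemma}\label{neck}
Suppose that $1$ is not an eigenvalue of the monodromy of $\cL$ at $\infty$. Let $f_0\in k[t]$ satisfy $f_0(0)=1$. Then, as $G_{k((s))}$-modules,
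$$
 H\bigl(\cL\otimes\chi(f_0(st))\bigr)\cong H(\cL)\oplus H\bigl(\cL_\infty\otimes\chi(f_0(st))\bigr).
$$
If $\cL$ carries a form, this is an orthogonal decomposition.
\end{lemma}

\begin{proof}
Blow up $\pp^1_{k[[s]]}$ at the point $s=0$, $t=\infty$. The special fibre consists of two lines, with coordinates $t$ and $st$. We compute the left side by nearby cycles.

Their stalk at the node is the cohomology of an annulus on which the monodromy has no eigenvalue $1$, so it vanishes. The cohomology is therefore the direct sum of one contribution from each line. The two are orthogonal, as their supports are disjoint. The first line contributes $H(\cL)$, since $f_0(st)$ reduces to $1$ on it. The contribution of the second line depends only on the restriction of $\cL$ to the punctured henselisation at $\infty$. So it is the same for $\cL$ and $\cL_\infty$. Finally $H(\cL_\infty)=0$.
\end{proof}

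The \emph{middle convolution} of a local system $\cN$ on the $x$-line is the local system on the $t$-line with stalks $H(\cN\otimes\chi(t-x))$. The next lemma is Katz's inversion formula \cite[Chapter 2]{Kat}; see also \cite{DR}. We recall the argument, since we need finite coefficients and the exact twist.

\begin{lemma}\label{mc}
Let $\cN$ be full, of weight $0$ and rank at least $2$, and let $\cL$ be its middle convolution. Then $\cL$ is full of weight $1$, and the local system $y\mapsto H(\cL\otimes\chi(t-y))$ is isomorphic to $\cN(-1)$.
\end{lemma}

\begin{proof}
Write $\chi$ for $\chi(x)$, extended by zero to $\A^1$. For a perverse $\F_p$-sheaf $\cP$ on $\A^1$, let $\Phi\cP=\cP*_!\chi[1]$ be the additive convolution. Its cohomology sheaves lie in degrees $-1$ and $0$, and the second has finite support. Since $H^*_c(\A^1_{\overline k},\chi)=0$, the K\"unneth formula gives $H^*_c(\A^1_{\overline k},\Phi\cP)=0$. Hence $\Phi\cP$ is perverse, and $\Phi$ is exact. It kills constant sheaves; in this proof, ``constant'' means geometrically constant.

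The stalk of $\chi*_!\chi$ at $y$ is the compactly supported cohomology of $\chi(t(y-t))$. The $H^1_c$ has rank one for all $y$ and forms a constant sheaf. The $H^2_c$ is $\chi(-1)(-1)$ at $y=0$ and vanishes elsewhere. So there is a natural map
$$
 \Phi^2\cP\to\cP\otimes\chi(-1)(-1)
$$
over $k$ with constant kernel and cokernel. Thus $\Phi$ is an autoequivalence of perverse sheaves modulo constant ones. It exchanges skyscraper sheaves with translates of $\chi[1]$.

Work over $\overline k$, and let $\cN'$ be an irreducible local system that is neither constant nor a translate of $\chi$. Then $\Phi(j_*\cN'[1])$ is concentrated in degree $-1$. It has exactly one non-constant composition factor, which is neither a skyscraper nor a translate of $\chi[1]$. Its generic fibre has no constant quotient, since its $H^2_c$ vanishes. The middle convolution $\cL'$ of $\cN'$ is the quotient of this generic fibre by the constant sheaf $(\cN'\otimes\chi(-x))^{I_\infty}$. So $\cL'$ has no constant quotient, and by duality no constant subsheaf. Therefore $j_*\cL'[1]$ is the non-constant factor.

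We apply this to the irreducible summands of $\cN$, and then to those of $\cL$. It shows that $\cL$ is semisimple with the same commutant as $\cN$, and that its middle convolution is $\cN\otimes\chi(-1)(-1)$. The factor $\chi(-1)$ disappears on replacing $y-t$ by $t-y$.
\end{proof}

\begin{corollary}\label{U}
In Lemma~\ref{mc}, suppose that $\cL\otimes\chi(t)$ has unipotent monodromy at $\infty$. Then
$$
 H(\cL)(1)\cong\bigl(\cN\otimes\chi(-x)\bigr)^{I_\infty}
$$
as $G_k$-modules, by an isomorphism that preserves the forms up to a scalar.
\end{corollary}

\begin{proof}
The isomorphism of Lemma~\ref{mc} preserves the forms up to a scalar, because $\cN$ is full. By Lemma~\ref{neck} with $f_0=1-t$ and $s=1/y$, over $k((1/y))$ we have
$$
 \cN(-1)\otimes\chi(-y)\cong H(\cL)\perp H\bigl(\cL_\infty\otimes\chi(1-t/y)\bigr).
$$
Inertia acts trivially on the first summand. Substituting $yt$ for $t$ shows that it acts on the second through the monodromy of $\cL_\infty$, whose only eigenvalue is $-1$.
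\end{proof}

Let $Z\subset\A^1$ be a finite reduced subscheme outside which $\cL$ is lisse. Let $B_g$ be the variety of monic squarefree polynomials of degree $2g$ with no root in $Z$. If $\cL$ has weight $1$, the spaces
$$
 V_f=H(\cL\otimes\chi(f))(1)
$$
form a local system of weight $0$ on $B_g$. Hall \cite{Hal} proved big monodromy theorems for such families by using reflections and transvections. We produce two opposite unipotent radicals instead, a strategy familiar from Venkataramana's work on the Burau representation \cite{Ven}.

\begin{proposition}\label{big}
Let $k=\C$, let $\cL$ be full of weight $1$, and let $g\geqslant4$. Then the monodromy group of $V=V_f$ on $B_g$ contains $G(V)$. A small loop around the discriminant acts unipotently.
\end{proposition}

\begin{proof}
Choose $f=(t-b_1)(t-b_2)f_1$, with $b_1,b_2$ in a small disc $\Delta$ that contains no other root and no point of $Z$. Put $\cF=j_*(\cL\otimes\chi(f))$ and $\cF'=j_*(\cL\otimes\chi(f_1))$. These agree outside $\Delta$. Let $T$ be the stalk of $\cF'$ on $\Delta$, and let $V'=H^1(\pp^1,\cF')$. By \eqref{euler},
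$$
 \rk V=\rk V'+2\rk T,\qquad \rk V'\geqslant4\rk T.
$$

Consider the relative cohomology $V_1=H^1(\pp^1,\Delta;\cF)=H^1(\pp^1,\Delta;\cF')$. As $H^0(\Delta,\cF)=0$, it is the kernel of $V\to H^1(\Delta,\cF)$. The long exact sequence for $\cF'$ gives
$$
 0\to T\to V_1\to V'\to0.
$$
The cup product on $V_1$ is the same for $\cF$ and $\cF'$, so it factors through $V'$. Counting ranks, we see that $T$ is isotropic in $V$ and $V_1=T^\perp$. Exchanging $b_1$ and $b_2$ inside $\Delta$ acts trivially on $V_1$. It is then trivial on $V/V_1$, which is dual to $T$. This proves the last assertion.

Let $R$ be the unipotent radical of the stabiliser of $T$, that is, the group of isometries acting trivially on $T$ and on $T^\perp/T$. Its action on $T^\perp$ gives a surjection $R\to\Hom_\F(V',T)$. The kernel consists of the skew-adjoint maps $V/T^\perp\to T$, and the commutator of lifts of $\phi,\psi$ is $\pm(\phi\psi^*-\psi\phi^*)$. Since $V'\neq0$ and $p$ is odd, these commutators generate the kernel. Thus $R/[R,R]=\Hom_\F(V',T)$.

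Let $\rho$ be the monodromy representation of $\cF'$ on $T$. Translate $\Delta$, together with $b_1$ and $b_2$, along a loop $\gamma\in\ker\rho$. An element of $V_1$ is an $\cF'$-torsor with a trivialisation on $\Delta$, and this motion changes the trivialisation by the holonomy along $\gamma$. So we obtain an element of $R$ whose image in $\Hom_\F(V',T)$ is, up to sign, the evaluation map $c\mapsto c(\gamma)$.

The evaluation maps form a subgroup stable under $\im\rho$. As $\rho$ is full, this subgroup is $\Hom_\F(V'/V'',T)$, where $V''$ consists of the classes that vanish on $\ker\rho$. Such classes come from $H^1(\im\rho,T)$. This group is zero, because a loop around a root of $f_1$ acts as $-1$. So $V''=0$. The monodromy group therefore contains a subgroup of the $p$-group $R$ that surjects onto $R/[R,R]$, and hence contains $R$.

We may assume that a third root $b_3$ lies close to $b_1$ and $b_2$. The pair $b_2,b_3$ gives $\tilde T$ and $\tilde R$ in the same way. By duality, $T=V_1^\perp$ is the image of $H^1_c(\Delta,\cF)$. So $T$ is the stalk of $\cL$ tensored with the cycle on $y^2=f(t)$ above $[b_1,b_2]$, and likewise for $\tilde T$ and $[b_2,b_3]$. These cycles have intersection number $\pm1$, so $T$ and $\tilde T$ pair perfectly. Thus $R$ and $\tilde R$ are the unipotent radicals of opposite proper parabolic subgroups. They generate the same group as all the unipotent elements do \cite[\S6]{BT}, and this group is $G(V)$.
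\end{proof}

\begin{theorem}\label{criterion}
Let $k\subset K$ be a rational field, and $\cL$ a local system of weight $1$ on $\A^1_k\setminus Z$. Put $U=H(\cL)(1)$ and $\cT=\cL_\infty\otimes\chi(t)$. Suppose that
\begin{enumerate}[label=(\alph*)]
\item $\cL$ is full;
\item the monodromy $\mu$ of $\cT$ satisfies $(\mu-1)^2=0$, and the stalk of $\cT$ at $t=1$ is cyclotomic over $K$;
\item $G_k$ acts on $U$ through $G(U)$, and $U$ is cyclotomic over $K$.
\end{enumerate}
Then there is a space $Q$ of rank $2\rk\cL$ with the following property. For every multiple $g\geqslant4$ of $e$ with $2g\geqslant\deg Z$, the group $G(U\perp Q^g)$ has a cyclotomic realisation.
\end{theorem}

\begin{proof}
\emph{Step 1: the space $Q$.}
Choose $b\in2+64\eps^p(1+\eps\cO)$ transcendental over $k$, and replace $k$ by $k(b)$. Put $f_0=t^2-bt+1$. The elliptic curve $E\colon y^2=tf_0(t)$ has split multiplicative reduction over $K$, and
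$$
 j(E)=256\,(b^2-3)^3/(b^2-4)\in\eps^{-p}(1+\eps\cO).
$$
Its Tate parameter is therefore a $p$-th power, and $H(\chi(tf_0))=H^1(E_{\overline K},\F_p)$ is cyclotomic over $K$. Define
$$
 Q=H(\cL_\infty\otimes\chi(f_0))(1)=H(\cT\otimes\chi(tf_0))(1).
$$
It has rank $2\rk\cL$ by \eqref{euler}. We claim that it is cyclotomic over $K$.

By (b), over $K'=K(\zeta_p)$ the sheaf $\cT$ comes from a representation of the cyclic group $\Gal(K'(t^{1/p})/K'(t))$. Over $\F_p$ it is a sum of Jordan blocks $\cJ$ of size $1$ or $2$. A block of size $1$ contributes $H^1(E_{\overline K},\F_p)$, and a block of size $2$ contributes an extension of this module by itself.

The involution $(t,y)\mapsto(1/t,\,y/t^2)$ of $E$ acts on $H^1(E_{\overline K},\F_p)$ by a sign. The substitution $t^{1/p}\mapsto t^{-1/p}$ inverts the cyclic group. So it lifts to $\cJ$, acting by $1$ on the invariant line and by $-1$ on the quotient. We get a $G_{K'}$-equivariant automorphism of the extension that acts by opposite signs on the two pieces. The extension splits, and the claim follows.

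\emph{Step 2: the degenerate fibre.}
Put $k'=k((\eps_1))\cdots((\eps_g))$ and $s_i=\eps_i^{pe}$, and let
$$
 f^*=\prod_{i=1}^gs_i^{-2}f_0(s_it)\ \in B_g(k').
$$
Twisting by a monic quadratic does not change $\cL_\infty$. Nor does rescaling $t$ by $s_i$, since $s_i$ is a $2p$-th power and the monodromy of $\cL_\infty$ has order dividing $2p$. Applying Lemma~\ref{neck} $g$ times gives
\begin{equation}\label{fibre}
 V_{f^*}\cong U\perp Q^g
\end{equation}
as spaces with an action of $G_{k'}$. By (c) and $e\mid g$, the character $\delta$ is trivial on this representation. By (c) and Step 1, the representation is cyclotomic over $\Lambda=K((\eps_1))\cdots((\eps_g))$.

\emph{Step 3: the family.}
Let $P_Z$ be the monic polynomial defining $Z$. Let $B$ be the variety of pairs $(f,w)$, where $f\in B_g$, $\deg w<\deg Z$ and $f\equiv w^e\bmod P_Z$. It is open in an affine space, with coordinates given by $w$ and by the monic quotient of $f$ by $P_Z$. Geometrically, $B\to B_g$ is the abelian cover that extracts an $e$-th root of each $f(z)$, $z\in Z$. By Hensel's lemma, $f^*$ lifts to $B(k')$.

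Embed $k$ in $\C$. The group $G(V)$ is perfect, so by Proposition~\ref{big} the geometric monodromy group on $B$ contains it. The group $H_1(B_g(\C),\mathbb Z)$ is free on the loops around the discriminant and around the hyperplanes $f(z)=0$. The character $\delta$ kills the first loop, which acts unipotently, and $\delta^e=1$. Hence $\delta$ is geometrically trivial on $B$, and comes from a character of $G_k$. This character is trivial by \eqref{fibre}, as $G_{k'}\to G_k$ is onto.

So the arithmetic and geometric monodromy groups on $B$ both equal $G(V)$. The lift of $f^*$ is the required point of $B(\Lambda)$.
\end{proof}

\section{Construction of the local system}

\begin{construction}\label{con}
Let $W$ be a space of rank $r$, where $r=2$ in type S and $r=3$ otherwise. Let $\Gamma_0=I(W)$. Its representation on $W$ is full. Indeed, the natural module is absolutely irreducible, and its Frobenius twists are pairwise non-isomorphic; in type L, none of them is isomorphic to its dual.

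Put $N=2|\Gamma_0|$, and embed $\Gamma_0$ in $S_N$ by its regular action on half of the letters. All involutions of $\Gamma_0$ are then conjugate in $S_N$; let $\tau$ be one of them. Let $\iota$ be a transposition of two unused letters, and put
$$
 \Gamma=\Gamma_0\times\langle\iota\rangle\subset S_N,
$$
with $\iota$ acting on $W$ as $-1$. Four more unused letters give a subgroup $S_4$ that centralises $\Gamma$ and meets it trivially.

Choose $m\geqslant0$, and take $X/k_1$ from Proposition~\ref{curves}. Let $C=X/\Gamma$, and let $\cA$ be the local system of weight $0$ on $C$ defined by $W$. Put
$$
 d_0=[S_N:\Gamma],\qquad d=(m+1)d_0,\qquad h=\rk H(\cA).
$$
By Proposition~\ref{curves}(iii) and \eqref{euler}, neither $h$, nor the genus $g_C$, nor the number of branch points of $X\to C$ depends on $m$.

We choose disjoint reduced divisors $D_1,D_2,D_3$ on $C$ over $k_1$, of degrees $d_1,d_2,d_3$.
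\begin{itemize}
\item $D_1+D_2$ is the sum of the fibres of $x\colon C\to\pp^1$ over $\alpha,a_1,\dots,a_m$. The divisor $D_1$ consists of some whole fibres over the $a_j$, and some of the $d_0$ rational points over $\alpha$. Thus $d_1+d_2=d$, and $d_1$ can be any integer in $[0,d]$. We require $d_1\geqslant2g_C+1$.
\item In type S, $D_3=0$. Otherwise $D_3$ consists of $d_3\in\{1,2,3\}$ points over $\beta$ whose inertia groups are generated by \emph{reflections}, that is, involutions in $\Gamma_0$ with $(-1)$-eigenspace of rank $1$.
\end{itemize}
The reflections can be prescribed freely. Each one fixes a point of $X$ over $\beta$, and the translates of that point by $S_4$ have $24$ distinct images in $C$.
\end{construction}

\begin{lemma}\label{function}
There are a rational field $k$ with $k_1\subset k\subset K$, and a function $\pi\in k(C)$ with polar divisor $2D_1+D_2+D_3$, such that:
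\begin{enumerate}
\item the pull-back of $\pi$ to $X_K$ satisfies the hypotheses of Lemma~\ref{double};
\item $-\pi$ is a square in the completion of $k(C)$ at each point of $D_1$, and in the completion of $k(X)$ at each point above $D_3$;
\item some reduced geometric fibre of $\pi$ contains exactly one branch point of $X\to C$, and the inertia group there is $\langle\iota\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Riemann--Roch, taking leading coefficients gives an exact sequence
$$
 0\to L(D_1)\to L(2D_1+D_2+D_3)\to\bigoplus_{P\in D_1+D_2+D_3}k_1(P)\to0.
$$
Condition (ii) says that the coefficient at $P\in D_1+D_3$ has the form $\kappa_P\xi_P^2$, for a fixed $\kappa_P\in k_1(P)^\times$. Take as parameters the $\xi_P$, the coefficients at $D_2$, and an element of $L(D_1)$. They form an affine space over $k_1$ that dominates $L(2D_1+D_2+D_3)$.

On $X$, the function has double poles above $D_1+D_3$ and simple poles above $D_2$. They form a proper subset of $M$. The group $\Gamma$ preserves $M$, so it permutes the standard coordinates. Hence (i) imposes just one condition at each geometric pole on $C$, all of which are $K$-rational: the leading coefficient must lie in a given coset of $K^{\times p}$. Since $p$ is odd, this coset meets every coset of $K^{\times2}$. So (i) holds on a non-empty open set of $K$-points of the parameter space. Choose such a point with coordinates algebraically independent over $k_1$, and adjoin them to get $k$.

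Let $P_0\in C(\overline{k_1})$ be the image of a fixed point of $\iota$. It is not a pole. The zero divisor of $\pi-\pi(P_0)$ is the generic member through $P_0$ of a very ample linear system. By Bertini's theorem it is reduced and avoids the other branch points, which gives (iii).
\end{proof}

\begin{theorem}\label{seed}
Let $\cL$ be the middle convolution of $\cN=\pi_*\cA$. Then $\cL$ satisfies (a), (b) and (c) of Theorem~\ref{criterion}, and
$$
 \rk\cL=h+2rd+2(r-1)d_3,\qquad \rk U=rd_1+d_3,\qquad \deg Z\leqslant4d+c,
$$
where $c$ depends only on the abstract group $\Gamma_0$. Up to a common scalar, $U$ is the orthogonal sum of $d_1$ copies of $W$ with the form doubled, and the $(-1)$-eigenspaces of the reflections chosen for $D_3$.
\end{theorem}

\begin{proof}
(a) A stalk of $\cN$ is a sum of copies of $W$, indexed by the sheets of $\pi$. The monodromy permutes the copies transitively, and the stabiliser of one copy acts on it through all of $\Gamma$. By Lemma~\ref{function}(iii), some element acts as $-1$ on one copy and as $1$ on the others. The $\F_p$-span of the monodromy therefore contains the projections onto the copies. As $W$ is full, so is $\cN$. By Lemma~\ref{mc}, $\cL$ is full of weight $1$.

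The stalks of $\cL$ are the groups $H(\cA\otimes\chi(t-\pi))$, computed on $C$. Compare the local terms in \eqref{euler} with those for $\cA$. They increase by $r$ at each of the $2d_1+d_2+d_3$ zeros of $t-\pi$, and at each point of $D_2$. They change from $1$ to $r-1$ at the points of $D_3$. This gives $\rk\cL$. For $Z$ we may take the finite critical values of $\pi$, together with the finite images of the branch points of $X\to C$. Since $\deg\pi\leqslant2d+3$, Riemann--Hurwitz gives the bound on $\deg Z$.

(b) Let $Y_t$ be the double cover $y^2=1-\pi/t$ of $X$. It is a Galois cover of $C$ with group $\Gamma\times C_2$, and it trivialises $\cA\otimes\chi(1-\pi/t)$. The first cohomology of this group with coefficients in $W$ vanishes, as a central element acts by $-1$. So pull-back gives an embedding of local systems on the $t$-line,
$$
 \cL\otimes\chi(t)\hookrightarrow H^1(Y_{t,\overline k},\F_p)\otimes_{\F_p}W.
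$$
The local equations in the proof of Lemma~\ref{double} show that $Y_t$ has semistable reduction at $t=\infty$. Hence $(\mu-1)^2=0$, and $\mu^p=1$.

The pull-back of $\cL\otimes\chi(t)$ along $t=\eta^{-p}$ therefore extends across $\eta=0$. Its stalk there is the stalk of $\cT$ at $1$. By Krasner's lemma, it is isomorphic as a $G_K$-module to the stalk at any sufficiently small $\eta\in K^\times$. That stalk is cyclotomic by Lemma~\ref{double} and Proposition~\ref{periods}.

(c) By Corollary~\ref{U}, up to rescaling the form,
$$
 U\cong\bigoplus_{\pi(P)=\infty}\bigl(\cA\otimes\chi(-\pi)\bigr)^{I_P}.
$$
The sum is orthogonal, and the form on each summand is multiplied by the order of the pole. By Lemma~\ref{function}(ii), the summand is the stalk $\cA_P$ for $P\in D_1$. It is $0$ for $P\in D_2$, and it is the $(-1)$-eigenspace of the reflection for $P\in D_3$.

The points of $X$ over $\alpha$ and $\beta$ are rational. Together with Lemma~\ref{function}(ii), this shows that $G_k$ acts trivially on the summands over $\alpha$ and $\beta$. A fibre over $a_j$ contained in $D_1$ contributes $\Ind_\Gamma^{S_N}W$, on which $G_k$ acts through a homomorphism to $S_N$. This homomorphism is trivial on $G_K$ by Proposition~\ref{curves}(iv). So $G_K$ acts trivially on $U$.

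It remains to show that $\delta(\sigma)=1$ on $\Ind_\Gamma^{S_N}W$ for a transposition $\sigma$. Such a $\sigma$ exchanges some of the summands in pairs. It acts as $-1$ on the others, because $\iota$ is the only transposition in $\Gamma$. The group $S_4$ acts freely on $S_N/\Gamma$ from the right, commuting with $\sigma$. So the number of pairs and the number of remaining summands are both even. All the pairs contribute the same value of $\delta$, of order at most $2$, and so do all the remaining summands. Hence $\delta(\sigma)=1$.
\end{proof}

\section{The tame inverse Galois problem}

Theorems~\ref{criterion} and~\ref{seed} realise groups of dimension $rd_1+d_3+2g\rk\cL$. The next lemma will show that this takes every large value.

\begin{lemma}\label{ranks}
Fix positive integers $a,b$ and a residue class modulo $b$. Every sufficiently large integer $n'$ can be written as
$$
 n'=ag'\lambda+d_1,\qquad g'\geqslant\lambda,\qquad \lambda/14\leqslant d_1\leqslant\lambda/7,
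$$
with integers $g',d_1,\lambda$, where $\lambda$ lies in the given class and tends to infinity with $n'$.
\end{lemma}

\begin{proof}
Put $\phi(\lambda)=n'/(a\lambda)$. Let $\lambda$ run over the $30$ members of the class nearest to $\sqrt{bn'/(a(b+1/20))}$. As $n'\to\infty$,
$$
 \phi(\lambda)-\phi(\lambda+b)\to b+\tfrac1{20},\qquad \phi(\lambda)/\lambda\to1+\tfrac1{20b}.
$$
So the fractional part of $\phi$ moves around the circle in steps of about $1/20$. One of its values lies in $[1/14,1/7]$. For that $\lambda$, take $g'=\lfloor\phi(\lambda)\rfloor$.
\end{proof}

\begin{theorem}\label{main}
There is an $n_0(q)$ such that $G(V)$ has a cyclotomic realisation for every space $V$ of rank $n\geqslant n_0(q)$, of any of the four types. Consequently, for every number field $L$ and finite set of places $\Sigma$, there are infinitely many tame extensions $F/L$ with group $G(V)$ whose completions above each $v\in\Sigma$ lie in $L_v(\zeta_p)$.
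\end{theorem}

\begin{proof}
In type S, $n$ is even and $d_3=0$. Otherwise choose $d_3\in\{1,2,3\}$ with $d_3\equiv n\bmod3$. In both cases $n'=(n-d_3)/r$ is an integer.

Apply Lemma~\ref{ranks} with $a=2e$, $b=2rd_0$ and the class of $h+2(r-1)d_3$. For $n$ large, the resulting $\lambda$ has the form
$$
 \lambda=h+2rd+2(r-1)d_3,\qquad d=(m+1)d_0,\quad m\geqslant0.
$$
Put $g=erg'$. We have $\lambda/d\to2r\in\{4,6\}$ as $n\to\infty$. So for $n$ large,
$$
 2g_C+1\leqslant d_1\leqslant d,\qquad g\geqslant4,\qquad 2g\geqslant4d+c.
$$
Carry out Construction~\ref{con} with these values of $m$, $d_1$ and $d_3$. By Theorems~\ref{seed} and~\ref{criterion}, $G(U\perp Q^g)$ has a cyclotomic realisation, and
$$
 \rk(U\perp Q^g)=rd_1+d_3+2g\lambda=r(d_1+2eg'\lambda)+d_3=n.
$$

The type and the rank determine the group, except in type O with $n$ even. In that case we must obtain both discriminants. As $g$ is even, $U\perp Q^g$ and $U$ have the same determinant modulo squares. As $\rk U$ is even, the scalar in Theorem~\ref{seed} does not affect this determinant. The ternary form $W$ represents both square classes of $\F_q^\times$. So we may replace one reflection used for $D_3$ by a reflection in a vector of the other class. This changes the discriminant and leaves all ranks unchanged.

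The last assertion follows from Lemma~\ref{reduction}.
\end{proof}

\begin{theorem}\label{uniform}
In type S with $q=p$, the bound $n_0$ can be chosen independently of $p$.
\end{theorem}

\begin{proof}
In type S, Construction~\ref{con} only needs $\Gamma_0$ to be a subgroup of $\SL_2(q)$ of even order at least $6$ whose representation on $W$ is full. For $q=p$ we may take the quaternion group $Q_8$, which is an absolutely irreducible subgroup of $\SL_2(\F_p)$ for every odd $p$.

The numbers $d_0$, $g_C$ and $c$ are then independent of $p$. So is $h$, because every non-trivial inertia group of $X\to C$ acts on $W$ through $-1$. Finally $e=r=2$. These are the only constants in the proof of Theorem~\ref{main}.
\end{proof}

\end{document}
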